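# The (local) Kakeya problem on manifolds: Symmetric spaces and analytic metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sogge [Sog99] asked what happens to the Kakeya problem on locally symmetric spaces. Dai, Gong and Guo [DGG26] took up this question in dimension three. They obtained the dimension bound $2+1/11$ for generic analytic metrics, and conjectured a bound larger than $2$ for every analytic metric.

We prove that Kakeya sets and Nikodym sets have full Hausdorff dimension on every locally symmetric space, of any dimension and rank. The same holds on all geodesic orbit spaces and in all eight Thurston geometries.

On an arbitrary analytic Riemannian manifold of dimension $n$, we prove that Nikodym sets in the sense of Sogge have Minkowski dimension $n$. By the examples of Minicozzi and Sogge [MS97], this is false for smooth metrics. We also prove that Kakeya sets made of geodesics of length $\epsilon$ have lower Minkowski dimension at least $n-o(1)$ as $\epsilon\to0$.

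These results follow from a Kakeya inequality for polynomial curves that remains effective at scale $\delta$ for degrees up to a small multiple of $\log(1/\delta)$.

## 1. Introduction

The following conventions are in force throughout.

1. Manifolds are connected and have dimension $n\ge2$. A curve is a smooth map defined on $[0,1]$. Geodesics have constant speed.
2. $|A|$ is the outer Lebesgue measure of $A$ in the space or hypersurface under consideration. A zero-dimensional vector space has measure one.
3. $\mathcal N_\delta(A)$ is the number of cubes of the standard $\delta$-grid that meet $A$. We write $\dim_H$ for Hausdorff dimension and $\underline{\dim}_M$ for lower Minkowski dimension.
4. $\mathcal P_k$ is the space of polynomials $P=\sum_{j<k}p_j\sigma^j$ with $p_j\in\mathbb R^d$. It is identified with $\mathbb R^{kd}$ through the coefficients. We put $\|P\|_R=\sum_j|p_j|_\infty R^j$ and $\|P\|=\|P\|_1$. For real $s,t$ we have
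$$\|P(t+s\sigma)\|_R\le\|P\|_{|t|+|s|R}.\tag{1.1}$$
5. Constants $C$ depend only on $d$ or $n$. They never depend on the degree $k$, or on the dimension $N$ in Section 4.

### 1.1 Kakeya sets and Nikodym sets

**Definition 1.1.** Let $\mathcal C$ be a family of curves in a manifold $\mathcal M$, and let $0<\lambda\le1$. A set $E\subset\mathcal M$ is a *$\lambda$-Nikodym set* for $\mathcal C$ if there is a set $Y\subset\mathcal M$ with $|Y|>0$ and, for every $y\in Y$, a curve $\gamma_y\in\mathcal C$ with
$$\gamma_y(0)=y,\qquad|\{t\in[0,1]:\gamma_y(t)\in E\}|\ge\lambda.\tag{1.2}$$
It is a *$\lambda$-Kakeya set* for $\mathcal C$ if instead $Y$ has positive outer measure in a smooth hypersurface $S$, and every $\gamma_y'(0)$ is transverse to $S$. When $\mathcal C$ is not mentioned, it is the family of geodesics.

A relatively compact set is a *Nikodym set in the sense of Sogge* if, for some $r$, it is a $\lambda$-Nikodym set for geodesics of length at most $r$, for every $\lambda<1$.

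The last notion comes from [MS97] and [Sog99]. There $y$ may be an interior point of the geodesic; cutting the geodesic at $y$ gives (1.2).

In [DGGZ24] and [DGG26], Kakeya sets on a manifold are attached to the Carleson–Sjölin phase
$$\phi(\mathbf x;y)=\operatorname{dist}(\mathbf x,(y,\epsilon)),\tag{1.3}$$
written in Fermi coordinates. For each $|y|<\epsilon_\phi$, such a set contains the part lying in $\{|\mathbf x|<2\epsilon_\phi\}$ of a geodesic through $(y,\epsilon)$ and some point $(x,0)$ with $|x|<\epsilon_\phi$. It is therefore a $\lambda$-Kakeya set with $S=\{x_n=\epsilon\}$.

### 1.2 Manifolds with various symmetries

For a general smooth metric, the universal dimension bound is $(n+1)/2$ in odd dimensions [MS97] and $(n+2)/2$ in even dimensions [BG11]. For odd $n$, Minicozzi and Sogge constructed smooth metrics with a Nikodym set inside a submanifold of dimension $(n+1)/2$.

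For constant sectional curvature, better bounds were proved in [Sog99], [Xi17] and [DGGZ24]. Gao, Liu and Xi [GaLX25] reduced this case to the Euclidean one.

For non-constant curvature, the known improvements mostly concern $n=3$. Sogge obtained $7/3$ under his chaotic curvature condition. Guo, Liu and Xi [GLX25] obtained $15/7$ for generic metrics and restricted directions. Dai, Gong and Guo [DGG26] obtained $2+1/(2k-1)$ under a curvature condition indexed by $k$, and $2+1/11$ for generic metrics.

Two obstacles appear as soon as the curvature is not constant. Bourgain's condition fails [DGGZ24], and with it the $L^n$ bound for the Kakeya maximal function [Bou91], [GWZ24]. The totally geodesic surfaces needed in Wolff's hairbrush argument are also missing [GGN+26]. Both obstacles are present on $S^2\times\mathbb R$.

**Definition 1.2.** A *geodesic orbit space* is a homogeneous Riemannian manifold in which every geodesic is an orbit of a one-parameter group of isometries.

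Symmetric spaces, and more generally naturally reductive spaces, are geodesic orbit spaces; see [TV83].

### 1.3 Lines and polynomial curves

Wang and Zahl [WZ25] proved the Kakeya conjecture in $\mathbb R^3$. The preprints [OAI26] treat the maximal conjecture in $\mathbb R^3$ and the set conjecture in $\mathbb R^4$. A proof by OpenAI of the local smoothing conjecture, which is known to imply the Euclidean Kakeya conjecture, is the subject of [Wan26]. That account cites Alesker's quaternionic pluripotential theory, which is also the basis of Section 4 below. We have not compared the two arguments, and we claim no priority for the case of straight lines or for applying this theory to it. No Euclidean Kakeya result is used in our proofs.

Nadjimzadah [Nad26] discovered that polynomial curves lift to ruled submanifolds of a larger space. Thus the Euclidean conjecture in all dimensions implies results for curves of bounded degree. Lou [Lou26] used this lift over $\mathbb Q_p$. We use it as well.

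Geodesics are in general transcendental; on $S^2\times\mathbb R$ they are helices. The degree needed to approximate them at scale $\delta$ is unbounded as $\delta\to0$. The main work of this paper is to control the dependence on the degree.

## 2. Statement of main results

Our first theorem answers Sogge's question at the level of dimension.

**Theorem 2.1.** *Let $\mathcal M$ be a locally symmetric space of dimension $n$. More generally, let $\mathcal M$ be locally isometric to a geodesic orbit space, or to the geometry $\mathrm{Sol}$. Then for every $\lambda>0$, every $\lambda$-Kakeya set and every $\lambda$-Nikodym set in $\mathcal M$ has Hausdorff dimension $n$.*

**Corollary 2.2.** *On a three dimensional manifold modelled on any of the eight Thurston geometries, the Kakeya sets of the phase (1.3) have Hausdorff dimension $3$.*

The next theorem assumes no symmetry and no curvature condition.

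**Theorem 2.3.** *Let $\mathcal M$ be a real analytic Riemannian manifold of dimension $n$, and let $\mathcal K\subset\mathcal M$ be compact. There is $\epsilon_0>0$ with the following property. If $\epsilon\le\epsilon_0$, and $E\subset\mathcal K$ is a $\lambda$-Kakeya set or a $\lambda$-Nikodym set for geodesics of length at most $\epsilon$, then*
$$\underline{\dim}_ME\ \ge\ n-C\,\frac{\log\big(\lambda^{-1}\log(1/\epsilon)\big)}{\log(1/\epsilon)}.\tag{2.1}$$

**Corollary 2.4.** *Let $\mathcal M$ be a real analytic Riemannian manifold of dimension $n$.*

1. *Every Nikodym set in the sense of Sogge has Minkowski dimension $n$.*
2. *Let $\eta>0$. If $\epsilon$ is small enough and $\epsilon_\phi=\epsilon/10$, then every Kakeya set of the phase (1.3) has lower Minkowski dimension at least $n-\eta$.*

Item (1) shows that the counterexamples of [MS97] have no analytic counterpart.

For a general analytic metric and a fixed $\epsilon$, we do not prove that Kakeya sets have dimension exactly $n$. We also do not prove (2.1) for Hausdorff dimension. Remark 6.3 shows that removing the error term in (2.1) requires more than analyticity in the time variable.

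Theorem 2.1 is deduced from a statement with no geometry in it. The curves below need not belong to a finite dimensional family, and no non-degeneracy condition is imposed.

**Theorem 2.5.** *Let $\mathcal C$ be the family of all curves in $\mathbb R^n$ whose components extend to meromorphic functions of finite order on $\mathbb C$. Every $\lambda$-Kakeya set and every $\lambda$-Nikodym set for $\mathcal C$ has Hausdorff dimension $n$.*

Theorems 2.3 and 2.5 both rest on the following inequality.

**Theorem 2.6.** *Let $d,k\ge1$, $\rho\ge16$, $\delta>0$ and $0<\lambda\le1$. Let $\mathcal F$ be a finite family of polynomials $P\in\mathcal P_k$ with $\|P\|\le\rho^k\delta$. Suppose that each $P$ comes with a measurable set $T(P)\subset[0,1]$ with $|T(P)|\ge\lambda$. Put*
$$F=\{P(0):P\in\mathcal F\},\qquad E_t=\{P(t):P\in\mathcal F,\ t\in T(P)\}.$$
*Then*
$$\mathcal N_\delta(F)\le\Big(\frac{C\log\rho}{\lambda}\Big)^{10kd}\int_0^1\mathcal N_\delta(E_t)\,dt.\tag{2.2}$$

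Families are indexed, so a polynomial may occur several times with different sets $T(P)$.

Let us explain why the form of the constant matters. Write $L=\log(1/\delta)$ and suppose that $\|P\|\le1$. Estimates for lines in dimension $kd+1$ necessarily lose logarithms, so applying them to the lift of [Nad26] costs $L^{ck}$. A helix requires $k\sim L/\log L$, and then $L^{ck}$ is a power of $\delta$. In (2.2) we may take $\log\rho\sim L/k$, so the loss is only $(CL/k)^{10kd}$. This is $\delta^{-o(1)}$ whenever $k=o(L)$.

To obtain this gain we let the time variable range over $\mathbb R^3$, and we measure lifted sets by a Monge–Ampère capacity. We then pass to shorter and shorter time intervals, halving the degree at each step. The discarded coefficients are shown to have small capacity (Lemma 5.2). Together they supply the factor $k^{-kd}$ that turns $L$ into $L/k$.

## 3. Proof of corollaries

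### 3.1 Proof of Corollary 2.2

The spaces $\mathbb R^3$, $S^3$, $H^3$, $S^2\times\mathbb R$ and $H^2\times\mathbb R$ are symmetric. The geometries $\mathrm{Nil}$ and $\widetilde{SL_2}(\mathbb R)$ are naturally reductive [TV83]. The remaining geometry is $\mathrm{Sol}$. Theorem 2.1 applies in each case. ∎

### 3.2 Proof of Corollary 2.4

Suppose that (1.2) holds with $1/2<\lambda<1$. Then $\gamma_y$ spends at least half of the time interval $[0,2(1-\lambda)]$ in $E$. Hence a Nikodym set in the sense of Sogge is a $\frac12$-Nikodym set for geodesics of length at most $\epsilon$, for every $\epsilon>0$. Letting $\epsilon\to0$ in (2.1) proves item (1).

For item (2), the metric is nearly Euclidean on $\{|\mathbf x|\le2\epsilon\}$. The geodesic from $(y,\epsilon)$ to $(x,0)$ is transverse to $\{x_n=\epsilon\}$ and has length at most $2\epsilon$. Its final piece of length $\epsilon/20$ lies in the Kakeya set. Apply (2.1) with $\lambda=1/40$. ∎

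## 4. Proof of Theorem 2.6: A capacity on $(\mathbb R^3)^N$

We use a variant of the Bedford–Taylor capacity [BT82] for Alesker's quaternionic plurisubharmonic functions [Ale03]; compare [WanZ15]. Lemmas 4.1–4.3 are versions of standard facts in that theory. We include proofs because we need constants that are uniform in $N$. The strategy of making a function small on a set and propagating this along lines goes back to Dvir [Dvi09]; see also Arsovski [Ars24].

### 4.1 Preliminaries

A quaternionic $N\times N$ matrix is hyperhermitian if $A^*=A$. We use the following properties of its Moore determinant, from [Ale03, Section 1.1].

* **(D1)** $\det A$ is a real homogeneous polynomial of degree $N$ in $A$, equal to the product of the real eigenvalues of $A$.
* **(D2)** $\det(Z^*AZ)=\det A\cdot\det(Z^*Z)$ for every quaternionic $N\times N$ matrix $Z$.
* **(D3)** Let $D$ be the symmetric multilinear form with $D(A,\dots,A)=\det A$. Then $D(A_1,\dots,A_N)\ge0$ if all $A_j\ge0$. Moreover,
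$$D(\operatorname{diag}(0,\dots,0,1),A,\dots,A)=\tfrac1N\det A',$$
where $A'$ is $A$ without its last row and column.

Identify $\mathbb R^3$ with the imaginary quaternions, with standard basis $e_1,e_2,e_3$. Points of $(\mathbb R^3)^N=\mathbb R^N\otimes\mathbb R^3$ are written $X=(X_a)$, with $X_a=\sum_\alpha X_{a\alpha}e_\alpha$. For a real function $u$, define the hyperhermitian matrix
$$(Hu)_{ab}=\sum_{\alpha,\beta}\bar e_\alpha e_\beta\,\partial_{a\alpha}\partial_{b\beta}u.$$
For $\xi\in\mathbb H^N$ we have
$$\xi^*(Hu)\xi=\sum_{a,b,\alpha,\beta}\langle e_\alpha\xi_a,e_\beta\xi_b\rangle\,\partial_{a\alpha}\partial_{b\beta}u.\tag{4.1}$$
A continuous function $u$ is *psh* if (4.1) is a non-negative distribution for every $\xi$.

The coefficients in (4.1) are constant and form a Gram matrix. Hence being psh is a local property, preserved by translations, positive linear combinations, mollification and locally uniform limits. By the chain rule and mollification, $\chi(u_1,\dots,u_r)$ is psh whenever the $u_j$ are psh and $\chi$ is convex and non-decreasing in each variable.

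Taking $\xi=v\in\mathbb R^N$ in (4.1) shows that, for psh $u$,
$$\tau\mapsto u(X+v\otimes\tau)\ \text{ is subharmonic on }\mathbb R^3.\tag{4.2}$$
A psh function is also subharmonic on $\mathbb R^{3N}$, and it remains psh when $X_N$ is frozen.

Let $\mathcal A$ be the class of psh functions in $C^{1,1}_{\rm loc}$. For $u\in\mathcal A$ put $\operatorname{MA}(u)=N!\det Hu$. This is defined and non-negative almost everywhere.

**Lemma 4.1.** *Let $f,g,u,u_2,\dots,u_N\in C^{1,1}_{\rm loc}$, with $f$ compactly supported. Then*
$$\int f\,D(Hg,Hu_2,\dots,Hu_N)=\int g\,D(Hf,Hu_2,\dots,Hu_N),$$
*and $\int(\det H(u+f)-\det Hu)=0$.*

*Proof.* By cutting off and mollifying, we may assume that all the functions lie in $C_c^\infty$. Regard a frequency $\zeta\in(\mathbb R^3)^N$ as a quaternionic row vector. The symbol of $H$ is $-\zeta^*\zeta$.

By Fourier inversion, both sides of the first identity are integrals of $c\,\hat f(\zeta^0)\hat g(\zeta^1)\prod_{j\ge2}\hat u_j(\zeta^j)$ over $\{\zeta^0+\dots+\zeta^N=0\}$, each against its own multiplier. Let $Z$ have rows $\zeta^1,\dots,\zeta^N$. Since $\sum_js_j(\zeta^j)^*\zeta^j=Z^*\operatorname{diag}(s)Z$, property (D2) shows that the multiplier on the left is $\det(Z^*Z)/N!$.

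On the right, the first row is replaced by $\zeta^0=-\zeta^1-\dots-\zeta^N$. This replaces $Z$ by $RZ$, where $R$ is real and has determinant $-1$. By (D2), the multiplier is unchanged.

For the second identity, expand the difference by multilinearity and take $g=1$. ∎

For an open set $O$ and a compact set $K$ in $(\mathbb R^3)^N$, define
$$\operatorname{Cap}O=\sup\Big\{\int_O\operatorname{MA}(\varphi):\varphi\in\mathcal A,\ -1\le\varphi\le0\Big\},\qquad\operatorname{Cap}K=\inf_{O\supset K}\operatorname{Cap}O.$$
This capacity is monotone, finitely subadditive and translation invariant.

Let $A\in GL_N(\mathbb R)$ act on $\mathbb R^N\otimes\mathbb R^3$. Then $H(\varphi\circ A)=A^T\big((H\varphi)\circ A\big)A$, and $A$ multiplies volume by $|\det A|^3$. Therefore
$$\operatorname{Cap}(AK)=|\det A|\operatorname{Cap}K.\tag{4.3}$$

**Lemma 4.2.** *Let $u\in\mathcal A$ satisfy $\liminf_{|X|\to\infty}u\ge0$, and suppose that $u\le-h<0$ on a compact set $K$. Then*
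$$\operatorname{Cap}K\le h^{-N}\int_{\{u<0\}}\operatorname{MA}(u).$$

*Proof.* Let $0<\eta<h/4$ and $O=\{u<-h+\eta\}$. Given $\varphi\in\mathcal A$ with $-1\le\varphi\le0$, put $\varphi'=(h-4\eta)\varphi-2\eta$ and $w=\max_\eta(u,\varphi')$. Here $\max_\eta$ is a smooth, convex, non-decreasing function that equals the maximum when its arguments differ by at least $\eta$.

Then $w\in\mathcal A$, we have $w=\varphi'$ on $O$, and $w-u$ is supported in the compact set $\{u\le-\eta\}$. By Lemma 4.1,
$$(h-4\eta)^N\int_O\operatorname{MA}(\varphi)\le\int_{\{u<0\}}\operatorname{MA}(w)=\int_{\{u<0\}}\operatorname{MA}(u).$$
Take the supremum over $\varphi$ and let $\eta\to0$. ∎

**Lemma 4.3.** *Let $K\neq\emptyset$ be compact and let $O\supset K$ be open. There is $U\in\mathcal A$ such that $-1\le U\le0$, $U=-1$ on $K$, $U\to0$ at infinity, and $\operatorname{MA}(U)=0$ almost everywhere outside $O$. In particular, $\int\operatorname{MA}(U)\le\operatorname{Cap}O$.*

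*Proof.* Take $\psi\in C_c^\infty(O)$ with $-1\le\psi\le0$ and $\psi=-1$ on $K$. Let $\mathcal S$ be the set of psh functions that are $\le\psi$, and let $U=\sup\mathcal S$.

For the function $-(1+|X|^2)^{-1/2}$, the expression (4.1) equals
$$3(1+|X|^2)^{-5/2}\Big((1+|X|^2)|\xi|^2-\Big|\sum_aX_a\xi_a\Big|^2\Big)\ge0.$$
So $\mathcal S$ contains a large multiple of this function. It also contains $-1$. This gives the stated bounds on $U$ and its limit at infinity.

If $v\in\mathcal S$, then $v(\cdot+h)-\operatorname{Lip}(\psi)|h|\in\mathcal S$. Hence $U$ is Lipschitz. Since $\mathcal S$ is closed under maxima, Dini's theorem gives $U\in\mathcal S$. Next,
$$\tfrac12\big(U(\cdot+h)+U(\cdot-h)\big)-C_\psi|h|^2\in\mathcal S,$$
so the real Hessian of $U$ is bounded above. As $\Delta U\ge0$, it is also bounded below. Thus $U\in\mathcal A$.

By the strong maximum principle, $U<0$ everywhere. Hence $U<\psi$ outside $O$. Let $X^0\notin O$ be a point where $U$ has a second order Taylor polynomial $p$; almost every point has one. Suppose that $\det HU(X^0)>0$. For small $\eta>0$, the function
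$$\tilde p=p+\eta\big(r^2/2-|X-X^0|^2\big)$$
is psh. For small $r$, we have $\tilde p<\psi$ on the ball $|X-X^0|\le r$, and $\tilde p<U$ on its boundary. Replacing $U$ by $\max(U,\tilde p)$ in this ball gives an element of $\mathcal S$ that exceeds $U$ at $X^0$. This is a contradiction. ∎

### 4.2 Products

**Lemma 4.4.**

1. *For compact $K\subset(\mathbb R^3)^N$ and $K'\subset(\mathbb R^3)^{N'}$,*
$$\operatorname{Cap}(K\times K')\le2^{N+N'}\operatorname{Cap}K\operatorname{Cap}K'.$$
2. *Let $I_1,\dots,I_N\subset\mathbb R^3$ be segments of length $\ell\ge8$, in arbitrary positions. Let $\Omega_a$ be the closed $3$-neighbourhood of $I_a$. Then*
$$\operatorname{Cap}(\Omega_1\times\dots\times\Omega_N)\le(C\ell/\log\ell)^N.$$

*In particular, compact sets have finite capacity.*

*Proof.* For (1), take $U$ and $U'$ from Lemma 4.3 and put $u=U(X)+U'(X')+1$. Then $u=-1$ on $K\times K'$, and $\liminf u\ge0$ at infinity. Also $\operatorname{MA}(u)=\binom{N+N'}N\operatorname{MA}(U)\operatorname{MA}(U')$. Apply Lemma 4.2.

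For (2), let $h=\log(1+\ell/6)$ and
$$g_a(x)=-\frac1h\int_{I_a}\frac{dz}{|x-z|}.$$
This function is harmonic off $I_a$. It is $\le-1$ on $\Omega_a$, tends to $-\infty$ at $I_a$, and tends to $0$ at infinity. By the coarea formula and the divergence theorem, $g_a$ pushes the measure $|\nabla g_a|^2dx$ forward to $4\pi\ell/h$ times Lebesgue measure on $(-\infty,0)$.

Let $\chi$ be the convolution of $\max(-1,x_1,\dots,x_N)$ with a mollifier supported in $[-\frac18,\frac18]^N$. Put
$$u=\chi\big(g_1(X_1),\dots,g_N(X_N)\big)+\tfrac14.$$
Since $\chi$ does not depend on $x_a$ where $x_a<-2$, the function $u$ is smooth. It is $\le-1/2$ on $\prod\Omega_a$ and positive near infinity.

Off the segments we have $Hu=Z^*(\nabla^2\chi)Z$ with $Z=\operatorname{diag}(\nabla g_a)$. So $u$ is psh, and by (D2),
$$\int\operatorname{MA}(u)\le N!\,(4\pi\ell/h)^N\int_{\mathbb R^N}\det\nabla^2\chi.$$
The last integral is the volume of the range of $\nabla\chi$. This range lies in the simplex $\{p_a\ge0,\ \sum p_a\le1\}$, which has volume $1/N!$. Apply Lemma 4.2. ∎

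Quaternionic multiplication plays no further role. From now on, a real number $t$ regarded as a point of $\mathbb R^3$ means $te_1$.

**Lemma 4.5.** *Let $0<r\le1\le W$, and let $A\subset[-W,W]^N$ be compact. Put*
$$A_r=\{X:(X_{a1})_a\in A,\ X_{a2}^2+X_{a3}^2\le r^2\text{ for all }a\}.$$
*Then $|A|\le\big(C\log(2W/r)\big)^N\operatorname{Cap}A_r$.*

*Proof.* Choose a smooth function $0\le f\le r^{-2}$ on $\mathbb R^3$ that equals $r^{-2}$ on the cylinder with axis $[-W,W]$ and radius $r$, and is supported in the doubled cylinder. Its Newtonian potential $V$ satisfies $\Delta V=-f$ and $0\le V\le\Lambda:=C\log(2W/r)$.

The function $\varphi=-(N\Lambda)^{-1}\sum_aV(X_a)$ is admissible in the definition of capacity, and
$$\int_{A_r}\operatorname{MA}(\varphi)=N!\,(N\Lambda)^{-N}\pi^N|A|\ge\Lambda^{-N}|A|.\qquad∎$$

### 4.3 Propagation along lines

A *line* in $(\mathbb R^3)^N\times\mathbb R^3$ is a map
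$$l(\tau)=(X+v\otimes\tau,\tau),\qquad\tau\in\mathbb R^3,$$
where $X\in(\mathbb R^3)^N$ and $v\in\mathbb R^N$.

**Lemma 4.6.** *Let $M\ge2$ be an integer, let $s=1/M$, and let $b_i=\{\tau:|\tau-is|\le s\}$ for $0\le i<M$. Let $K,K'\subset(\mathbb R^3)^{N+1}$ be compact. Suppose that every point of $K$ equals $l(\tau)$ for some $|\tau|\le1$ and some line $l$ such that $l(b_i)\subset K'$ for at least $\lambda M$ indices $i$. Then*
$$\operatorname{Cap}K\le(C\lambda^{-1}\log M)^{N+1}\operatorname{Cap}K'.$$

*Proof.* Take $U$ from Lemma 4.3 for $K'$ and an open set $O\supset K'$. Fix a line $l$ as in the statement, and put
$$V(\tau)=\sum_i\min\big(1,s/|\tau-is|\big),$$
summed over the indices with $l(b_i)\subset K'$. Then $V\le\Lambda:=C\log M$. Moreover $V$ is harmonic outside these balls, tends to $0$ at infinity, and is at least $\lambda/2$ on the unit ball.

By (4.2), $U\circ l$ is subharmonic. It is non-positive, and it equals $-1$ on these balls. The maximum principle gives $U\circ l\le-V/\Lambda$. Hence $U\le-\lambda/(2\Lambda)$ on $K$. Apply Lemma 4.2 and take the infimum over $O$. ∎

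**Lemma 4.7.** *Let $K\subset(\mathbb R^3)^N$ and $K'\subset(\mathbb R^3)^{N+1}$ be compact. Suppose that for every $X\in K$ there is a line $l$ with $l(0)=(X,0)$ and $l(\tau)\in K'$ for all $|\tau|=1$. Then $\operatorname{Cap}K\le4^N\operatorname{Cap}K'$.*

*Proof.* We may assume that $K'\subset\{|\tau|=1\}$. Take $U$ from Lemma 4.3 for an open set $O$ with $K'\subset O\subset\{|\tau|>1/2\}$. Write $U_\tau=U(\cdot,\tau)$. By (4.2), $U_0=-1$ on $K$. Choose $\eta>0$ such that $U_\tau\le-3/4$ on $K$ whenever $|\tau|\le\eta$.

Let $\omega$ be a smooth radial probability density supported in $\{|\tau|\le\eta\}$, and let $g=-|\tau|^{-1}*\omega$. Then $\Delta g=4\pi\omega$ and $0\le-g\le1/|\tau|$.

Let $\chi\ge-1/4$ be smooth, convex and non-decreasing, with $\chi(x)=x$ for $x\ge-1/8$. The function $f=\chi(U)-U$ is non-negative and compactly supported. It is at least $1/4$ where $U<-1/2$. By (D3) and Lemma 4.1,
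$$\begin{aligned}
4\pi\iint\omega(\tau)f\operatorname{MA}(U_\tau)\,dX\,d\tau&=(N+1)!\int f\,D(Hg,HU,\dots,HU)\\
&=(N+1)!\int g\,D\big(H\chi(U)-HU,HU,\dots,HU\big)\\
&\le\int(-g)\operatorname{MA}(U)\ \le\ 2\operatorname{Cap}O.
\end{aligned}$$
So there is $|\tau|\le\eta$ with $\int_{\{U_\tau<-1/2\}}\operatorname{MA}(U_\tau)\le\operatorname{Cap}O$. Apply Lemma 4.2 to $U_\tau+1/2$ with $h=1/4$. ∎

## 5. Proof of Theorem 2.6: Induction on the degree

By scaling, we take $\delta=1$. By rounding $k$ and $\rho$ upwards, it suffices to prove (2.2) with exponent $5kd$ when $k$ is a power of two and $\rho$ is an integer.

### 5.1 The lifted sets

Let $\widehat{\mathcal P}_k=\mathcal P_k\otimes\mathbb R^3=(\mathbb R^3)^{kd}$ be the space of polynomials of degree $<k$ with coefficients in $(\mathbb R^3)^d$. It contains $\mathcal P_k=\mathcal P_k\otimes e_1$. The norms $\|\cdot\|_R$ and the inequality (1.1) extend to it, with $|\cdot|_\infty$ now denoting the largest Euclidean length of the $d$ components.

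For $w\in\mathcal P_{k-1}$ and $\tau\in\mathbb R^3$, write
$$(\tau-\sigma)w=w\otimes\tau-(\sigma w)\otimes e_1\in\widehat{\mathcal P}_k.$$
The map $\tau\mapsto(P+(\tau-\sigma)w,\tau)$ is a line. For real $\tau=t$, evaluation at $\sigma=t$ returns $P(t)$. For real times, this is a form of the lift in [Nad26].

For a compact set $B\subset\mathcal P_{k-1}$, define
$$K_k(\mathcal F,B)=\big\{(P+z+(\tau-\sigma)w,\ \tau):\ P\in\mathcal F,\ z\in\widehat{\mathcal P}_k,\ \|z\|\le1+2^{-k},\ w\in B,\ |\tau|\le1\big\}.$$
Define also
$$B_{k,\rho}=\{w\in\mathcal P_{k-1}:\|\sigma w\|_{\rho^4}\le\rho^{10k}\},\qquad\mu_k(\mathcal F)=\int_0^1\big|E_t+(2-2^{-k})[-1,1]^d\big|\,dt.$$

**Proposition 5.1.** *There is $C_1=C_1(d)$ such that, with $q=\lambda^{-1}\log\rho$,*
$$\frac{\operatorname{Cap}K_k(\mathcal F,B_{k,\rho})}{|B_{k,\rho}|}\le(C_1q)^{4kd}\,k^{-kd}\,\mu_k(\mathcal F).\tag{5.1}$$

*Proof of Theorem 2.6, assuming Proposition 5.1.* Write $B=B_{k,\rho}$, and put
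$$A=\{P+x-\sigma w:\ P\in\mathcal F,\ x\in[-\tfrac12,\tfrac12]^d,\ w\in B\}\subset\mathcal P_k.$$
Fubini's theorem, applied to the constant coefficient, gives $|A|\ge2^{-d}\mathcal N_1(F)|B|$. Moreover $A\subset[-W,W]^{kd}$ with $W=3\rho^{10k}$.

Let $r=1/(2k)$. Every point of $A_r$ has the form $P+z-\sigma w$ with $\|z\|\le1$. So Lemma 4.7 applies to $A_r$ and $K_k(\mathcal F,B)$. Together with Lemma 4.5 and (5.1), this gives
$$\mathcal N_1(F)\le(Ck\log\rho)^{kd}\,\frac{\operatorname{Cap}K_k(\mathcal F,B)}{|B|}\le(Cq)^{5kd}\mu_k(\mathcal F).$$
Finally, $\mu_k(\mathcal F)\le C\int_0^1\mathcal N_1(E_t)\,dt$. ∎

### 5.2 The high order coefficients

For $m\ge1$, put
$$B'_m=\{w\in\mathcal P_{m-1}:|w(j/m)|_\infty\le2^m\text{ for }1\le j\le m-1\},$$
$$Z_m=\{z+(\tau-\sigma)w:\ z\in\widehat{\mathcal P}_m,\ \|z\|\le2,\ |\tau|\le1,\ w\in B'_m\}\subset\widehat{\mathcal P}_m.$$

**Lemma 5.2.** *We have $\|w\|\le22^m$ for all $w\in B'_m$, and*
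$$\operatorname{Cap}Z_m\le C^m\,m^{-md}\,|B'_m|.$$

*Proof.* The case $m=1$ is trivial, so let $m\ge2$. The $j$-th Lagrange polynomial for the nodes $1/m,\dots,(m-1)/m$ has norm at most
$$\frac{(2m)^{m-2}}{(j-1)!\,(m-1-j)!}.$$
These bounds sum to $(4m)^{m-2}/(m-2)!\le(4e)^m$. Since $8e<22$, the first claim follows.

Let $\Delta_r=\prod_{1\le i<j\le r}\frac{j-i}m$. The evaluation map $\operatorname{ev}(y)=(y(j/m))_{j=1}^m$ on $\mathcal P_m$ has determinant $\Delta_m^d$. Similarly,
$$|B'_m|=2^{(m+1)(m-1)d}\Delta_{m-1}^{-d},\qquad\frac{\Delta_m}{\Delta_{m-1}}=\frac{m!}{m^m}\ge e^{-m}.\tag{5.2}$$

Cover the unit ball of $\mathbb R^3$ by $C8^m$ balls of radius $2^{-m}$ with centres in the unit ball. Let $\tau$ lie in the one centred at $\bar\tau$, and let $y=z+(\tau-\sigma)w\in Z_m$.

For $j<m$, every component of $y(j/m)$ lies within distance $3$ of the segment $[-2^m,2^m]\cdot(\bar\tau-j/m)$. This segment has length at most $2^{m+2}$. For $j=m$, we have $|y(1)|_\infty\le4\cdot22^m$. By subadditivity, Lemma 4.4 and (4.3),
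$$\Delta_m^d\operatorname{Cap}Z_m=\operatorname{Cap}(\operatorname{ev}Z_m)\le C8^m\cdot2^{md}\cdot\Big(\frac{C2^m}m\Big)^{(m-1)d}\cdot(C22^m)^d.$$
The right side is at most $C^m2^{m(m-1)d}m^{-md}$. Comparing with (5.2) finishes the proof. ∎

### 5.3 Proof of Proposition 5.1

We induct on $k$, proving (5.1) for all admissible $\rho$, $\lambda$ and $\mathcal F$.

If $k=1$, the polynomials are constants and $B_{1,\rho}=\{0\}$. The set $K_1$ is covered by $C\mathcal N_1(F)$ products of unit balls. By Fubini's theorem, $\mu_1(\mathcal F)\ge\lambda\mathcal N_1(F)$. So (5.1) holds if $C_1$ is large.

Now let $k=2m$, and write $B=B_{k,\rho}$. The constants $C$ below do not depend on $C_1$.

**Step 1: passing to short intervals.** Let $s=\rho^{-3}$. For $0\le i<\rho^3$, put
$$\mathcal F_i=\{P\in\mathcal F:|T(P)\cap[is,(i+1)s]|\ge\lambda s/2\}.$$
Every $P$ belongs to at least $\lambda/(2s)$ of these families. Let $K^i$ be the part of $K_k(\mathcal F_i,B)$ where $|\tau-is|\le s$; this ball is contained in $\{|\tau|\le1\}$. Since $kd+1\le2kd$, Lemma 4.6 gives
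$$\operatorname{Cap}K_k(\mathcal F,B)\le(Cq)^{2kd}\sum_i\operatorname{Cap}K^i.\tag{5.3}$$

**Step 2: rescaling.** Fix $i$ and let $t=is$. Put
$$P^*(\sigma)=P(t+s\sigma),\qquad w^*(\sigma)=s\,w(t+s\sigma).$$
Let $\mathcal F_i^*$ and $B^*$ be the images of $\mathcal F_i$ and $B$ under these two maps. By (1.1), the map
$$(y,\tau)\mapsto\big(y(t+s\sigma),(\tau-t)/s\big)$$
sends $K^i$ into $K_k(\mathcal F_i^*,B^*)$. It is a real affine map of determinant $s^{dk(k-1)/2-1}$, while $|B^*|=s^{dk(k-1)/2}|B|$. By (4.3),
$$\frac{\operatorname{Cap}K^i}{|B|}\le s\,\frac{\operatorname{Cap}K_k(\mathcal F_i^*,B^*)}{|B^*|}.\tag{5.4}$$

**Step 3: replacing $B^*$ by a product.** Let
$$Q=\{w_0+c\,\sigma^{m-1}+\sigma^mw_1:\ w_0\in B_{m,\rho^2},\ c\in[-2^{-k},2^{-k}]^d,\ w_1\in B'_m\}.$$
We claim that $Q\subset B^*$. For $w^*\in Q$, Lemma 5.2 gives
$$\|\sigma w^*\|_{\rho^8}\le\rho^{20m}+\rho^{8k}(1+22^m)\le2\rho^{10k}.$$
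By (1.1), the polynomial $w(\sigma)=s^{-1}w^*((\sigma-t)/s)$ satisfies
$$\|\sigma w\|_{\rho^4}\le\rho^7\|w^*\|_{\rho^3+\rho^7}\le\rho^{-1}\|\sigma w^*\|_{\rho^8}\le\rho^{10k}.$$
Thus $w\in B$, which proves the claim.

Both $Q$ and $B^*$ are symmetric convex bodies. A maximal packing by translates of $Q/2$ centred in $B^*$ shows that $B^*$ is covered by at most $3^{kd}|B^*|/|Q|$ translates $\bar w+Q$.

The set $K_k(\mathcal F_i^*,\bar w+Q)$ is the image of $K_k(\mathcal F_i^*,Q)$ under $(y,\tau)\mapsto(y+(\tau-\sigma)\bar w,\tau)$. This is a real affine map of determinant one. Hence
$$\frac{\operatorname{Cap}K_k(\mathcal F_i^*,B^*)}{|B^*|}\le3^{kd}\,\frac{\operatorname{Cap}K_k(\mathcal F_i^*,Q)}{|Q|}.\tag{5.5}$$

**Step 4: halving the degree.** Write $P^*=P_0+\sigma^mP_1$ with $P_0,P_1\in\mathcal P_m$. By (1.1), we have $\|P_0\|\le\rho^k=(\rho^2)^m$ and
$$\|P_1\|\le s^m\|P^*\|_{1/s}\le s^m\|P\|_2\le\rho^{-3m}(2\rho)^k=(4/\rho)^m\le2^{-k}.\tag{5.6}$$
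Let $\mathcal F_i^0$ be the family of the polynomials $P_0$ with $P\in\mathcal F_i$, equipped with the sets
$$T(P_0)=\{\sigma\in[0,1]:t+s\sigma\in T(P)\}.$$
This family satisfies our hypotheses with $(k,\rho,\lambda)$ replaced by $(m,\rho^2,\lambda/2)$, so that $q$ is replaced by $4q$. By (5.6) and the inequality $2\cdot2^{-k}\le2^{-m}$,
$$\sum_is\,\mu_m(\mathcal F_i^0)\le\mu_k(\mathcal F).\tag{5.7}$$

Let $(y,\tau)\in K_k(\mathcal F_i^*,Q)$. Split $y=y_0+\sigma^my_1$ and $z=z_0+\sigma^mz_1$, with all four pieces in $\widehat{\mathcal P}_m$. Then
$$\begin{aligned}
y_0&=P_0+\big(z_0+(c\otimes\tau)\sigma^{m-1}\big)+(\tau-\sigma)w_0,\\
y_1&=(P_1+z_1-c)+(\tau-\sigma)w_1.
\end{aligned}$$
We have $\|z_0+(c\otimes\tau)\sigma^{m-1}\|\le1+2^{-m}$ and $\|P_1+z_1-c\|\le2$. So, after permuting coordinates,
$$K_k(\mathcal F_i^*,Q)\subset K_m(\mathcal F_i^0,B_{m,\rho^2})\times Z_m.$$
Also $|Q|=2^{(1-k)d}|B_{m,\rho^2}||B'_m|$. Lemma 4.4(1), Lemma 5.2 and the induction hypothesis now give
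$$\frac{\operatorname{Cap}K_k(\mathcal F_i^*,Q)}{|Q|}\le C^k\,m^{-md}\cdot(4C_1q)^{4md}\,m^{-md}\,\mu_m(\mathcal F_i^0).\tag{5.8}$$

Note that $m^{-2md}=2^{kd}k^{-kd}$. Combining (5.3), (5.4), (5.5), (5.7) and (5.8), we obtain
$$\frac{\operatorname{Cap}K_k(\mathcal F,B)}{|B|}\le(Cq)^{2kd}(C_1q)^{2kd}\,k^{-kd}\,\mu_k(\mathcal F).$$
The induction closes if $C_1\ge C$. This proves Proposition 5.1, and with it Theorem 2.6. ∎

## 6. Proof of Theorem 2.3 and Theorem 2.5

### 6.1 Two lemmas

**Lemma 6.1.** *Let $(\gamma_y)_{y\in Y}$ be curves in $\mathbb R^n$ as in either part of Definition 1.1, and let $0<\eta<1$. After replacing $Y$ by a subset of positive outer measure, the following holds for all sufficiently small $\delta$.*

*Let $Y'\subset Y$, let $G\subset\mathbb R^n$ be open and bounded, and let $k\ge1$, $\rho\ge16$ and $2\delta^\eta\le\lambda'\le1$. Suppose that for each $y\in Y'$ we have $|\{t:\gamma_y(t)\in G\}|\ge\lambda'$, and that there is a polynomial $P_y$ of degree $<k$ with*
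$$\|P_y\|\le\rho^k\delta,\qquad\sup_{[0,1]}|\gamma_y-P_y|_\infty\le\delta.\tag{6.1}$$
*Then*
$$\delta^{2\eta-n}|Y'|\le(C\log\rho/\lambda')^{10kn}\,\mathcal N_\delta(G).$$

*Proof.* Let $\Gamma=\{\gamma_y(t):y\in Y',\ 0\le t\le\delta^\eta\}$. We first show that
$$\mathcal N_\delta(\Gamma)\ge\delta^{2\eta-n}|Y'|.\tag{6.2}$$
In the Nikodym case this is clear, since $Y'\subset\Gamma$.

In the Kakeya case, let $\nu=\lceil1/\eta\rceil$, and use local coordinates $(x',x_n)$ in which $S=\{x_n=0\}$. This changes covering numbers and measures by bounded factors. By countable subadditivity we may shrink $Y$, and reflect $x_n$ if necessary, so that the following holds for one constant $M\ge1$. Every $\gamma_y$ begins as a graph $x'=g_y(x_n)$ over $[0,1/M]$, inside a fixed compact part of the chart. Moreover $\|g_y\|_{C^\nu}\le M$, and the curve reaches height $x_n$ by time $Mx_n$.

Let $r=\delta^\eta/M$. On $[0,1]$, the function $\sigma\mapsto g_y(r\sigma)$ is within $\delta$ of its Taylor polynomial of degree $<\nu$. Choose one $y$ from each grid cube that meets $Y'$. Apply Theorem 2.6 to the corresponding Taylor polynomials, with parameters $(d,k,\rho,\lambda)=(n-1,\nu,\nu M/\delta,1)$. We get
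$$\delta^{1-n}|Y'|\le\delta^{-o(1)}\int_0^1\mathcal N_\delta\big(\{g_y(r\sigma):y\in Y'\}\big)\,d\sigma\le\delta^{-o(1)}\,\frac\delta r\,\mathcal N_\delta(\Gamma).$$
This proves (6.2) for small $\delta$, uniformly in $Y'$.

Next, choose one point $\gamma_y(t)$ of $\Gamma$ in each grid cube that meets $\Gamma$. Associate with it the polynomial $P_y(t+(1-t)\sigma)$ and the set
$$\{\sigma\in[0,1]:\gamma_y(t+(1-t)\sigma)\in G\}.$$
The polynomial has norm at most $\rho^k\delta$ by (1.1), and the set has measure at least $\lambda'/2$. For this family, $\mathcal N_\delta(\Gamma)\le C\mathcal N_\delta(F)$, and every $E_\sigma$ lies within distance $C\delta$ of $G$. Theorem 2.6 with $d=n$, together with (6.2), finishes the proof. ∎

**Lemma 6.2.** *Let $E\subset\mathcal M$ be a $\lambda$-Kakeya set, with curves $(\gamma_y)_{y\in Y}$.*

1. *Let $\Pi:\widetilde{\mathcal M}\to\mathcal M$ be a surjective submersion. For every $y\in Y$ and every point of $\Pi^{-1}(y)$, suppose that a lift of $\gamma_y$ starting at that point is given. Then $\Pi^{-1}(E)$ is a $\lambda$-Kakeya set for these lifts.*
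2. *Let $y_0\in Y$ be a point all of whose neighbourhoods meet $Y$ in positive outer measure; such a point exists. Let $\Psi:\mathcal M\to\mathcal M'$ be smooth, and a local diffeomorphism at $y_0$. Then $\Psi(E)$ is a $\lambda$-Kakeya set for the curves $\Psi\circ\gamma_y$.*

*In both cases, if the new set has full Hausdorff dimension, then so does $E$. The same statements hold for Nikodym sets.*

*Proof.* Locally $\Pi$ is a coordinate projection. By Fubini's theorem, $\Pi^{-1}(Y)$ has positive outer measure in the hypersurface $\Pi^{-1}(S)$, and the lifts are transverse to this hypersurface. Also $\dim_H\Pi^{-1}(E)\le\dim_HE+\dim\widetilde{\mathcal M}-\dim\mathcal M$.

For (2), the point $y_0$ exists by countable subadditivity. Restrict $Y$ and $S$ to a small neighbourhood of $y_0$, and recall that smooth maps do not increase Hausdorff dimension. The Nikodym case is the same, with no transversality to check. ∎

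### 6.2 Proof of Theorem 2.3

Cover a neighbourhood of $\mathcal K$ by finitely many compact pieces of analytic charts. By Cauchy's existence theorem for holomorphic differential equations, there is $r_0>0$ with the following property. A unit speed geodesic starting in one of these pieces stays in a fixed compact part of that chart for time $r_0$, and extends holomorphically to $|t|\le r_0$. After scaling the coordinates, this extension is bounded by $1$.

Let $R=\epsilon^{-1/2}$. If $\epsilon$ is small, then $16\le R\le r_0/\epsilon$, and $Y$ is covered by our pieces. We may assume that $Y$ lies in one of them. Then the $j$-th Taylor coefficient of each $\gamma_y$ is at most $R^{-j}$. Its Taylor polynomial therefore satisfies (6.1) with
$$\rho=R,\qquad k=\big\lceil\log(1/\delta)/\log R\big\rceil+1.$$

Apply Lemma 6.1 with $Y'=Y$ and $\lambda'=\lambda$. Take $G$ to be the open $\delta$-neighbourhood of the portion of $E$ in the fixed compact part of the chart. Letting $\delta\to0$ and then $\eta\to0$, we obtain
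$$\underline{\dim}_ME\ge n-10n\,\frac{\log(C\lambda^{-1}\log R)}{\log R}.\tag{6.3}$$
This implies (2.1). ∎

**Remark 6.3.** The proof of (6.3) uses only that the curves are bounded and holomorphic on $|t|\le R$. In that generality, and for $\lambda=1/2$, the error term is sharp up to a factor $O(\log\log R)$. Define $\theta$ by $(1+R)^\theta=\sqrt2$, and consider the planar curves
$$\gamma_\omega(t)=\Big(\sum_{j\ge1}\omega_j2^{-j}(1-t)^{\lfloor\theta j\rfloor},\ t\Big),\qquad\omega_j\in\{0,1\}.$$
They are uniformly bounded on $|t|\le R$, and their initial points fill $[0,1]\times\{0\}$. For every $j$, their union over $1/2\le t\le1$ is covered by $2^j$ strips of width $O(2^{-(1+\theta)j})$. So this $\frac12$-Kakeya set has dimension at most $2-\theta/(1+\theta)$, where $\theta\sim1/\log R$.

### 6.3 Proof of Theorem 2.5

Assume first that the curves $\gamma_y$ are entire. After shrinking $Y$, there is $M\ge1$ such that
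$$|\gamma_y(t)|_\infty\le M\exp(|t|^M)\qquad\text{for all }t\in\mathbb C,\ y\in Y.$$
Let $\delta$ be small, and put $L=\log(1/\delta)$ and $R=L^{1/M}$. By Cauchy's inequality, the $j$-th Taylor coefficient of $\gamma_y$ is at most $M\delta^{-1}R^{-j}$. So the Taylor polynomial satisfies (6.1) with
$$\rho=R,\qquad k=\lceil3L/\log R\rceil=O(L/\log L).\tag{6.4}$$

Suppose that $\dim_HE<\alpha<n$. Choose $\eta>0$ with $\alpha(1+\eta)<n-2\eta$, and shrink $Y$ as in Lemma 6.1. Put $\delta_j=\exp(-(1+\eta)^j)$. Let $j_0$ be so large that $\sum_{j\ge j_0}j^{-2}<\min(\lambda,|Y|)$.

We may assume that $E$ is bounded, since the curves are uniformly bounded on $[0,1]$. Cover $E$ by open balls of radii $r_i\le\delta_{j_0}$ with $\sum r_i^\alpha\le1$. Let $G_j$ be the union of those balls with $\delta_{j+1}<r_i\le\delta_j$. Then
$$\mathcal N_{\delta_j}(G_j)\le C\delta_j^{-\alpha(1+\eta)}.$$

Let $Y_j$ be the set of $y\in Y$ with $|\{t:\gamma_y(t)\in G_j\}|\ge j^{-2}$. By (1.2), the sets $Y_j$ with $j\ge j_0$ cover $Y$. Hence $|Y_j|\ge j^{-2}$ for some $j\ge j_0$.

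Apply Lemma 6.1 with $\delta=\delta_j$, $Y'=Y_j$, $G=G_j$, $\lambda'=j^{-2}$ and the parameters (6.4). Since $j=O(\log L)$, we obtain
$$\delta^{2\eta-n}\le\exp\Big(O\Big(\frac{L\log\log L}{\log L}\Big)\Big)\,\delta^{-\alpha(1+\eta)}.$$
The implicit constants do not depend on $j_0$. For large $j_0$ this contradicts the choice of $\eta$. So $\dim_HE=n$.

Now let the curves be meromorphic. The poles of the components of $\gamma_y$, counted with multiplicity, avoid $[0,1]$. They are symmetric under conjugation and have a finite exponent of convergence. Their canonical product $g_y$ is entire of finite order and positive on $[0,1]$, with $g_y(0)=1$. The function $g_y\gamma_y$ is also entire of finite order.

Consider the submersion $\Pi(x,x_0)=x/x_0$ from $\mathbb R^n\times(0,\infty)$ onto $\mathbb R^n$. For each $x_0>0$, the entire curve $x_0\,(g_y\gamma_y,g_y)$ is a lift of $\gamma_y$ starting at $(x_0y,x_0)$. Lemma 6.2(1) and the entire case finish the proof. ∎

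## 7. Proof of Theorem 2.1

A locally symmetric space is locally isometric to a symmetric space. The universal cover of a geodesic orbit space is again a geodesic orbit space. So in all cases $\mathcal M$ is locally isometric to a simply connected homogeneous model $\mathcal M_0$, which is either a geodesic orbit space or $\mathrm{Sol}$.

The universal cover of $\mathcal M$ maps to $\mathcal M_0$ by the developing map, which is a local isometry. Applying both parts of Lemma 6.2, we may assume that $\mathcal M=\mathcal M_0$.

### 7.1 Geodesic orbit spaces

Let $\mathcal G$ be the universal cover of the identity component of the isometry group, and let $m=\dim\mathcal G$. Fix $o\in\mathcal M$. The map $\Pi(g)=g\cdot o$ is a surjective submersion.

Each $\gamma_y$ has the form $t\mapsto\exp(t\xi_y)\cdot y$, with $\xi_y$ in the Lie algebra of $\mathcal G$. For $g\in\Pi^{-1}(y)$, the curve $\exp(t\xi_y)g$ is a lift starting at $g$. By Lemma 6.2(1), $\Pi^{-1}(E)$ is a Kakeya set, or a Nikodym set, for these lifts. Let $g_0$ be a point as in Lemma 6.2(2) for this set.

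By Ado's theorem, $\mathcal G$ has a real matrix representation $\pi$ with injective differential. Thus $\pi$ is an immersion into a space of matrices. Choose a linear map $\Lambda$ from that space to $\mathbb R^m$ such that $\Psi=\Lambda\circ\pi$ is a local diffeomorphism at $g_0$. The curves
$$\Psi\big(\exp(t\xi_y)g\big)=\Lambda\big(e^{t\,d\pi(\xi_y)}\pi(g)\big)$$
are entire of order at most one. By Theorem 2.5, $\Psi(\Pi^{-1}(E))$ has Hausdorff dimension $m$. By Lemma 6.2, $\dim_HE=n$.

### 7.2 The geometry Sol

Here the metric on $\mathbb R^3$ is $e^{2z}dx^2+e^{-2z}dy^2+dz^2$. Put $w=e^{2z}$. Along a geodesic of speed $c$, the quantities $a=wx'$ and $b=y'/w$ are constant, and
$$z''=\frac{a^2}w-b^2w,\qquad(z')^2=c^2-\frac{a^2}w-b^2w.$$
It follows that
$$w''=-6b^2w^2+4c^2w-2a^2.$$

If $b=0$, this is a linear equation with constant coefficients. If $b\ne0$, then $p=c^2/3-b^2w$ satisfies $p''=6p^2+\text{const}$. So $p$ is a constant or a translate of a possibly degenerate Weierstrass function $\wp$. Such a function and its primitive $-\zeta$ are meromorphic of order at most two.

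In both cases $w$ and $y=\int bw$ are meromorphic of finite order. By the isometry $(x,y,z)\mapsto(y,x,-z)$, so is $x$. Theorem 2.5, applied in the coordinates $(x,y,w)$, finishes the proof of Theorem 2.1. ∎

## References

[Ale03] S. Alesker, *Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables*, Bull. Sci. Math. 127 (2003), 1–35.

[Ars24] B. Arsovski, *The p-adic Kakeya conjecture*, J. Amer. Math. Soc. 37 (2024), 69–80.

[BT82] E. Bedford and B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982), 1–40.

[Bou91] J. Bourgain, *$L^p$-estimates for oscillatory integrals in several variables*, Geom. Funct. Anal. 1 (1991), 321–374.

[BG11] J. Bourgain and L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011), 1239–1295.

[DGG26] S. Dai, L. Gong and S. Guo, *The (local) geometry of oscillatory integrals on manifolds: Dimension three*, arXiv:2606.12927.

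[DGGZ24] S. Dai, L. Gong, S. Guo and R. Zhang, *Oscillatory integral operators on manifolds and related Kakeya and Nikodym problems*, arXiv:2310.20122.

[Dvi09] Z. Dvir, *On the size of Kakeya sets in finite fields*, J. Amer. Math. Soc. 22 (2009), 1093–1097.

[GaLX25] C. Gao, D. Liu and Y. Xi, *Curved Kakeya sets and Nikodym problems on manifolds*, arXiv:2503.11574.

[GGN+26] S. Guo, L. Guth, A. Nadjimzadah, M. Shen and R. Zhang, *Curved Kakeya problems and the projective geometry of paths*, arXiv:2607.27629.

[GLX25] S. Guo, D. Liu and Y. Xi, *Curved Kakeya sets for generic phases in odd dimensions*, arXiv:2508.17706.

[GWZ24] S. Guo, H. Wang and R. Zhang, *A dichotomy for Hörmander-type oscillatory integral operators*, Invent. Math. 238 (2024).

[Lou26] Y. Lou, *P-adic curved Kakeya sets, projection theorem and covering numbers*, arXiv:2609.22485.

[MS97] W. Minicozzi and C. Sogge, *Negative results for Nikodym maximal functions and related oscillatory integrals in curved space*, Math. Res. Lett. 4 (1997), 221–237.

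[Nad26] A. Nadjimzadah, *Lifting curved Kakeya sets to linear Kakeya sets*, arXiv:2609.06299.

[OAI26] OpenAI, *The Kakeya maximal conjecture in three dimensions* and *Every four-dimensional Kakeya set has full Hausdorff dimension*, preprints, github.com/openai/math, 2026.

[Sog99] C. Sogge, *Concerning Nikodym-type sets in 3-dimensional curved spaces*, J. Amer. Math. Soc. 12 (1999), 1–31.

[TV83] F. Tricerri and L. Vanhecke, *Homogeneous structures on Riemannian manifolds*, London Math. Soc. Lecture Note Ser. 83, 1983.

[WanZ15] D. Wan and W. Zhang, *Quasicontinuity and maximality of quaternionic plurisubharmonic functions*, J. Math. Anal. Appl. 424 (2015).

[WZ25] H. Wang and J. Zahl, *Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions*, arXiv:2502.17655.

[Wan26] X. Wang, *OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective*, arXiv:2611.30274.

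[Xi17] Y. Xi, *On Kakeya–Nikodym type maximal inequalities*, Trans. Amer. Math. Soc. 369 (2017).
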